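\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Mb}{\overline M}
\newcommand{\one}{\mathbf 1}
\newcommand{\Yuk}{\mathsf Y}
\newcommand{\vir}{\mathrm{vir}}
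\newcommand{\reg}{\mathrm{reg}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\del}{\partial}

\title{An Algebraic Mirror Theorem for Crepant Resolutions\\
of Quotient Singularities in Dimension Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every finite subgroup $G$ of $\SL(3,\C)$ we construct a system of linear differential equations with rational coefficients which governs the genus zero Gromov--Witten theory of $[\C^3/G]$ and of all projective crepant resolutions of $\C^3/G$. Mirror symmetry predicts such a Picard--Fuchs system, but for general non-abelian $G$ no mirror is known. We obtain the system from the equivariant volumes of spaces of polynomial maps into $\C^3/G$. It follows that the Yukawa couplings are rational functions. A single rational cubic form, depending only on $G$, has the triple product of each projective crepant resolution as a limit at infinity, and gives class multiplication constants of $G$ at the origin. This provides an answer to a question of Degeratu and Walpuski.
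\end{abstract}

\section{Introduction}

Let $G$ be a finite subgroup of $\SL(3,\C)$ and let $\pi\colon Y\to X:=\C^3/G$ be a projective crepant resolution. Such resolutions exist \cite{BKR}, and usually there are several. By Ito and Reid \cite{IR}, the exceptional divisors $E_1,\dots,E_r$ correspond to the conjugacy classes $C_1,\dots,C_r$ of age one, called \emph{junior}, and they form a basis of $H^2(Y,\Q)$. Thus this vector space is independent of $Y$, but the triple product on it is not. For $G$ acting freely away from the origin, Degeratu and Walpuski \cite{DW} used rigid Hermitian--Yang--Mills connections on the tautological bundles to extract a part of the triple product which depends on $G$ alone. They asked how the whole product varies with the resolution.

Mirror symmetry predicts the shape of the answer. There should be an \emph{algebraic} variety attached to $G$, carrying a flat connection and a rational cubic form, the Yukawa coupling. Each resolution should appear as a point at infinity, and the orbifold $\cX:=[\C^3/G]$ as an interior point. Near each of these points a transcendental change of coordinates should turn the Yukawa coupling into a generating series of Gromov--Witten invariants. For abelian $G$ this follows from the toric mirror theorems \cite{Giv98,CCIT,CIJ}. Bryan and Gholampour \cite{BG1,BG2} computed the quantum cohomology of the $G$-Hilbert scheme for $G\subset\SL(2,\C)$ and $G\subset\mathrm{SO}(3)$, and Brini, Ma and Strachan \cite{BMS} found mirrors in the first case. For these groups there is no compact exceptional divisor in the threefold, and no change of coordinates is needed to make the quantum product rational. We know of no construction of a mirror, or of its Picard--Fuchs system, for general $G$.

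Our main result is that the predicted algebraic structure exists for every $G$. Write $\cY$ for either $\cX$ or $Y$. The scalars $T=\C^*$ act on $\cY$, with equivariant parameter $\lambda$. The small equivariant quantum product depends on $\tau=\sum t_j\phi_j$, where $\phi_j$ is the class of $E_j$ or of the twisted sector $C_j$. For $\cX$ it is a formal power series in $t$. For $Y$ it is a formal series in the monomials $Q^\beta=\prod Q_j^{\beta\cdot E_j}$, where $Q_j=e^{t_j}$ and $\beta$ is an effective curve class. It defines the quantum connection $\nabla_j=z\del_{t_j}+\phi_j*$.

\begin{Theorem}\label{thm:main}
Let $G$ be a finite subgroup of $\SL(3,\C)$. There is a graded free module $\cM$ over $\C(c_1,\dots,c_r)[\lambda,z]$, with a flat connection, a flat pairing and a section $\one$, all depending only on $G$, such that the following hold for $\cY=\cX$ and for every projective crepant resolution $\cY=Y$:
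\begin{enumerate}\itemsep=0pt
\item[$(1)$] The quantum product converges near $t=0$, respectively near the large radius limit.
\item[$(2)$] There is a convergent change of coordinates $c=c^\cY(t)$ of the form
\begin{equation}\label{eq:mirror}
c_j^\cX=t_j+O(t^2),\qquad c^Y_j=Q_j\Big(1+\sum_{\beta\ne0}\mu_j(\beta)Q^\beta\Big).
\end{equation}
\item[$(3)$] Under this change of coordinates $\cM$ becomes meromorphically isomorphic to the quantum connection of $\cY$. The isomorphism preserves degrees and pairings, and takes $\one$ to the unit.
\end{enumerate}
\end{Theorem}

The essential point is that the coefficients of $\cM$ are rational functions of $c$. This gives the following description of the triple products. Integrals over $Y$ are defined by $T$-equivariant localisation; $\int_YE_iE_jE_l$ is the usual intersection number if $E_i\cap E_j\cap E_l$ is compact.

\begin{Theorem}\label{thm:triple}
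For every finite $G\subset\SL(3,\C)$ there are rational functions $\Yuk_{ijl}\in\C(c_1,\dots,c_r)$, depending only on $G$, with the following properties:
\begin{enumerate}\itemsep=0pt
\item[$(1)$] For $\cY=\cX$ and for every projective crepant resolution $\cY=Y$,
\[
\sum\Yuk_{ijl}\,\frac{dc_i}{c_i}\frac{dc_j}{c_j}\frac{dc_l}{c_l}=\sum\Big(\int_\cY\phi_i*\phi_j*\phi_l\Big)\,dt_i\,dt_j\,dt_l\qquad\text{when } c=c^\cY(t).
\]
\item[$(2)$] If $-\sum a_jE_j$ is ample on $Y$, then
\[
\int_YE_iE_jE_l=\lim_{R\to\infty}\Yuk_{ijl}\big(e^{Ra_1},\dots,e^{Ra_r}\big).
\]
\item[$(3)$] The function $\Yuk_{ijl}/(c_ic_jc_l)$ is regular at $c=0$, with value
\[
|G|^{-1}\,\#\{(g_1,g_2,g_3)\in C_i\times C_j\times C_l\colon g_1g_2g_3=1\}.
\]
\end{enumerate}
\end{Theorem}

\begin{Remark}
If $Y$ is a moduli space of $\theta$-stable $G$-constellations, as in \cite{CI,DW}, one can take its GIT polarisation in (2). The stability parameter then enters the triple product only through the direction in which $c$ tends to infinity. For $G=\Z_3$ acting by scalars, $\Yuk=9c^3/(c^3+27)$ is the familiar Yukawa coupling of local $\PP^2$. Its limit at infinity is $E^3=9$, and $\Yuk/c^3$ equals $1/3$ at the origin.
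\end{Remark}

An algebraic connection can be continued along any path which avoids its poles. So we also obtain the comparison of small quantum cohomologies conjectured by Ruan \cite{Ruan} and Coates, Iritani and Tseng \cite{CIT}. For the earlier non-abelian cases, which satisfy the hard Lefschetz condition, see \cite{BG3,Hu,BM}.

\begin{Corollary}\label{cor:crc}
There is a dense Zariski open set $M\subset\C^r$ such that the quantum product of $Y$ continues meromorphically along every path in $M$ starting near the large radius limit. At a general end point near $c=0$, the resulting graded Frobenius algebra is isomorphic to the quantum cohomology of $\cX$. The $J$-functions satisfy $J_Y=\mathbb U J_\cX$ for a constant, degree preserving symplectic transformation $\mathbb U$.
\end{Corollary}

We construct $\cM$ from the singular variety $X$ itself. For $k\ge1$ let $Z_k$ be the space of polynomial maps $f\colon\C\to X$ with leading term $\zeta^k\cdot x_0$, where $x_0\in X$ is very general. Each irreducible component $Z$ of $Z_k$ has an equivariant volume $\vol(Z)\in\Q_{>0}$. Its general member has $m_j(Z)$ branch points with monodromy in $C_j$, and no others. Define the polynomial
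\begin{equation}\label{eq:Pi}
\Pi_k(c):=\sum_{Z\subset Z_k}\vol(Z)\,c_1^{m_1(Z)}\cdots c_r^{m_r(Z)}.
\end{equation}
The module $\cM$ is the system of all differential equations, depending polynomially on $k$, which these polynomials satisfy. It is linked to Gromov--Witten theory by the next result, valid in every dimension. Here $P_\cY$ is one component of the $J$-function and $w_1,\dots,w_n\ge0$ are integers; both are defined in Section~\ref{sec:qc}.

\begin{Theorem}\label{thm:period}
Let $G\subset\SL(n,\C)$ be finite and let $Y$ be a projective crepant resolution of $\C^n/G$. For $\cY=[\C^n/G]$ and for $\cY=Y$ there are formal series $c^\cY$ as in \eqref{eq:mirror} such that
\[
P_\cY(k,t)=(kw_1)!\cdots(kw_n)!\;\Pi_k\big(c^\cY(t)\big)\qquad\text{for all }k\ge1.
\]
\end{Theorem}

The main step in its proof is a locality statement, Proposition~\ref{prop:product}: each intersection of a general free rational curve with $E_j$ multiplies its virtual weight by a universal series $c_j^\cY$. Character theory then shows that in dimension three the one function $P_\cY$ determines the entire quantum connection.

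Several ideas come from earlier work. Computing a $J$-function in two ways on a space of parametrised curves goes back to Givental \cite{Giv96}, and Braverman \cite{Bra} expressed the $J$-functions of flag varieties as volumes of spaces of based maps. The bundles we use are those which define shift operators \cite{Iri17}. For toric varieties, Chan, Cho, Lau and Tseng \cite{CCLT} identified the inverse mirror map with a count of discs with sphere bubbles. McLean \cite{McL} compared birational Calabi--Yau manifolds through curves which only see a common open set, and Keel and Yu \cite{KY} built mirror algebras from naive curve counts. Lemma~\ref{lem:lift} is in the spirit of de Fernex and Docampo \cite{dFD}.

\begin{Remark}
We do not give a closed formula for $\Pi_k$ when $G$ is non-abelian, and we do not construct a mirror variety. Nor do we treat higher genus, or identify $\mathbb U$ with a Fourier--Mukai transform. The assumption $n=3$ enters Theorem~\ref{thm:main} only through Lemma~\ref{lem:three}.
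\end{Remark}

Section~\ref{sec:qc} fixes notation for quantum connections, and Section~\ref{sec:based} introduces the spaces $Z_k$. The locality statement is proved in Section~\ref{sec:mult} and Theorem~\ref{thm:period} in Section~\ref{sec:period}. In Section~\ref{sec:PF} we construct $\cM$ and prove convergence, and in Section~\ref{sec:pairing} we compare the pairings. Section~\ref{sec:end} completes the proofs.

\section{Quantum connections}\label{sec:qc}

Until the end of Section~\ref{sec:period} the dimension is arbitrary. Let $V=\C^n$, $G\subset\SL(V)$, $X=V/G$ and $\cX=[V/G]$, and let $\pi\colon Y\to X$ be a projective crepant resolution. Denote by $N$ the number of conjugacy classes of $G$. An element with eigenvalues $e^{2\pi ia_1},\dots,e^{2\pi ia_n}$, where $0\le a_i<1$, has \emph{age} $\sum a_i$.

Since $X$ is $\Q$-factorial, $\pi$ is an isomorphism over $X^\reg$ and the preimage of the singular locus is $E_1\cup\dots\cup E_r$. The monodromy of $V\to X$ around $E_j$ lies in $C_j$ \cite{IR}. The odd cohomology of $Y$ vanishes, and $b_{2i}(Y)$ is the number of conjugacy classes of age $i$ \cite{IR,Bat}. The connected group $T$ preserves each of the finitely many crepant valuations. As $Y$ is the blow-up of an ideal defined by these valuations, the action of $T$ lifts to $Y$. Hence $H_T^*(Y)$ and the Chen--Ruan cohomology $H^*_T(\cX)$ are free $\C[\lambda]$-modules of rank $N$ with the same Hilbert series. We use complex degrees, so that $\lambda$, $z$ and $\phi_j$ have degree one. The divisors $E_j$ carry their natural equivariant structure.

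Choose a basis $p_1,\dots,p_r$ of $\bigoplus\Z E_j$ consisting of ample divisors, and write $\tau=\sum p_a\log q_a$. Then $Q^\beta=\prod q_a^{\beta\cdot p_a}$, and the large radius limit is $q=0$. Let $K_Y$ and $K_\cX$ be the fraction fields of $\C[[q]]$ and $\C[[t]]$. (No canonical divisors will be denoted by these symbols.) Set
\[
H_\cY:=H_T^*(\cY)\otimes K_\cY[z].
\]

We recall some standard facts; see \cite{Giv96,AGV,Iri09,Iri17}. The evaluation maps on the spaces of stable maps to $\cY$ are proper, because $\cY$ is proper over the affine variety $X$. So the quantum product is defined without inverting $\lambda$. The operators $\nabla_j$ on $H_\cY$ commute and have degree one. The pairing $(a,b):=\int_\cY a(-z)\,b(z)$ takes values in $K_\cY[\lambda^{\pm1},z]$ and is perfect once $\lambda$ is inverted. It satisfies
\begin{equation}\label{eq:pairing}
z\del_{t_j}(a,b)=(a,\nabla_jb)-(\nabla_ja,b),\qquad(1,1)=\frac1{|G|\lambda^n}.
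\end{equation}
There is a fundamental solution $\mathsf S=1+O(z^{-1})$ which preserves degrees and the pairing and satisfies $\mathsf S\nabla_j=z\del_{t_j}\mathsf S$. The \emph{$J$-function} is $J_\cY:=\mathsf S1=1+\tau/z+O(z^{-2})$.

Fix a general point $x_0\in X^\reg$ and let $y_0\in\cY$ be the limit of $\zeta\cdot x_0$ as $\zeta\to0$. For $\cX$ this is the origin, in the untwisted sector. Let $w_1,\dots,w_n$ be the weights of $T$ on $T_{y_0}\cY$. They are non-negative, since an open set flows to the fixed component containing $y_0$. Write $E_j|_{y_0}=e_j\lambda$. The restriction $P_\cY:=J_\cY|_{y_0}$ has degree zero, so it is a function of $s:=\lambda/z$ and $t$. Explicitly,
\begin{align}
P_Y(s,t)&=e^{s\sum e_jt_j}\Big(1+\sum_{\beta\ne0}Q^\beta\Big\langle\frac{[y_0]}{z(z-\psi)}\Big\rangle_{0,1,\beta}\Big),\label{eq:PY}\\
P_\cX(s,t)&=1+\sum_{l\ge2}\frac1{l!}\Big\langle\tau,\dots,\tau,\frac{[y_0]}{z(z-\psi)}\Big\rangle_{0,l+1}.\label{eq:PX}
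\end{align}

We identify a conjugacy class with its sum in the centre $Z(\C G)$ of the group algebra. For an irreducible representation $\rho$, let $\omega_\rho\in\C^r$ be the vector of scalars by which $C_1,\dots,C_r$ act on $\rho$.

\begin{Lemma}\label{lem:P}
\begin{enumerate}\itemsep=0pt
\item[$(1)$] The coefficient of $Q^\beta$ in \eqref{eq:PY} is a rational function of $s$ with no poles in $s>0$.
\item[$(2)$] The coefficient of $t^\nu$ in \eqref{eq:PX} is a polynomial in $s$ of degree at most $|\nu|$, and
\[
P_\cX(s,x/s)=\sum_\rho\frac{(\dim\rho)^2}{|G|}\,e^{\omega_\rho\cdot x}+O(s^{-1}).
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
For (1) use virtual localisation \cite{GP}. On a fixed locus which contributes, the weight of $\psi$ is either zero or $-w_i\lambda/d$ with $d\ge1$. So the only denominators are powers of $s$ and of $1+w_is/d$.

For (2) set $z=1$. A correlator with $l$ junior insertions is $|G|$ times the integral of $\lambda^n\,e_T(R\Gamma f^*V)^{-1}(1-\psi)^{-1}$ over a space of $(l+1)$-pointed twisted stable maps to $BG$. This space has dimension $l-2$, and $R\Gamma f^*V$ has rank $n-l$. Hence the correlator is a polynomial in $s$ of degree at most $l$. Since $\int_{\Mb_{0,l+1}}\psi^{l-2}=1$, its coefficient of $s^l$ is the number of $l$-tuples in the prescribed classes with product one. The leading term of $P_\cX(s,x/s)$ is therefore the coefficient of the identity in $\exp(\sum x_jC_j)$. Expanding in central idempotents gives the formula.
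\end{proof}

\begin{Lemma}\label{lem:three}
Suppose that $n=3$. Then the vectors $\omega_\rho$ are pairwise distinct, and the ring $H^*(Y)$ is generated by $H^2(Y)$.
\end{Lemma}

\begin{proof}
For $g\ne1$ the ages of $g$ and $g^{-1}$ add up to $2$ or $3$, so one of these elements is junior. A class and its inverse act on $\rho$ by complex conjugate scalars. Thus $\omega_\rho$ determines the central character of $\rho$, and hence $\rho$.

The variety $Y$ retracts onto $\pi^{-1}(0)$. So its cohomology vanishes above degree four, and $H_4(Y,\mathbb R)$ is spanned by the compact $E_j$. Let $D$ be a non-zero combination of these and let $A$ be a general very ample divisor. Then $D|_A$ is a non-zero combination of curves contracted by the birational morphism $\pi|_A$, so $D^2A<0$. Therefore no non-zero element of $H_4$ annihilates all products of two divisors.
\end{proof}

\section{Spaces of based maps}\label{sec:based}

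Let $\mathbf P$ be $\PP^1$ or $\PP^1\times\PP^1$, and let $L$ be a line bundle on $\mathbf P$. The action of $T$ gives associated bundles $W_X$, $W_Y$ and $W_\cX$ over $\mathbf P$ with fibres $X$, $Y$ and $\cX$. The $E_j$ sweep out irreducible divisors $\cE_j\subset W_Y$; put $\cE:=\sum\cE_j$. We continue to write $\pi$ for the map $W_Y\to W_X$. Locally over $\mathbf P$ there is a holomorphic volume form $\Omega$ on $W_X^\reg$ which extends without zeros to $W_Y$ and to $W_\cX$.

We only consider genus zero stable maps whose degree over each factor of $\mathbf P$ is at most one, and is not zero over all factors. Since $X$ is affine, such a stable map to $W_X$ projects isomorphically onto a curve in $\mathbf P$.

\begin{Definition}
A stable map $f\colon C\to W_Y$ without markings is \emph{clean} if its projection to $\mathbf P$ is an embedding, $f^*TW_Y$ is globally generated, and $f^{-1}(\cE)$ is a reduced finite set of smooth points of $C$.
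\end{Definition}

Clean curves are unobstructed and have no automorphisms. They form a smooth open subscheme $\cN$ of the space of stable maps, and the evaluation map from the universal curve over $\cN$ to $W_Y$ is a submersion.

Now take $\mathbf P=\PP^1$ and $L=\cO(k)$ with $k\ge1$. A section of $W_X$ is a polynomial map $f\colon\C\to X$ for which $f(\infty):=\lim_{\zeta\to\infty}\zeta^{-k}\cdot f(\zeta)$ exists. Define
\[
Z_k:=\{f\colon f(\infty)=x_0\}.
\]
If $F$ is a $G$-invariant polynomial of degree $d$, then $F\circ f=F(x_0)\zeta^{kd}+\cdots$. The lower coefficients, for $F$ in a set of generators, embed $Z_k$ in an affine space. A second torus $S=\C^*$ acts by $(\sigma f)(\zeta)=\sigma^k\cdot f(\sigma^{-1}\zeta)$, with positive weights on this affine space. We denote its equivariant parameter by $z$. The only fixed point is $f_0(\zeta)=\zeta^k\cdot x_0$. For an invariant subvariety $Z$ of dimension $d$, equivariant integration gives $\int_Z1=\vol(Z)z^{-d}$, which defines $\vol(Z)$.

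\begin{Proposition}\label{prop:dim}
Fix a dense Zariski open subset $\cN'\subset\cN$. If $x_0$ is very general, then $Z_k$ has pure dimension $nk$, and the general point of each component is the image of a section in $\cN'$.
\end{Proposition}

\begin{proof}
Every $f\in Z_k$ lifts uniquely to a section of $W_Y$. These sections form countably many smooth strata. By generic smoothness a very general $x_0$ is a regular value of evaluation at $\infty$ on every stratum. So the pull-back of the vertical tangent bundle is generated at $\infty$ by global sections, and is therefore a sum of line bundles of non-negative degree; compare \cite[II.3.11]{Kol}. Its degree is $nk$, because the volume form of $Y$ has weight $n$. Hence the lifts form smooth varieties of dimension $nk$, whose union maps bijectively to $Z_k$.

For a family of sections with globally generated tangent bundle the evaluation map is smooth. So the general member is transverse to $\cE$, that is, clean. The sections of such a family which are not in $\cN'$ form a nowhere dense closed subset. It meets the fibre over a very general $x_0$ in dimension less than $nk$.
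\end{proof}

The general member of a component $Z$ thus meets $\cE_j$ transversally in $m_j(Z)$ points. These are the points where the induced $G$-cover of $\C$ has monodromy in $C_j$. Hence the polynomial \eqref{eq:Pi} is defined without reference to $Y$.

\begin{Remark}
Let $G=\Z_3$ act by scalars on $\C^3$. The general based map is $a^{1/3}\cdot(b_1,b_2,b_3)$, where $a$ is monic of degree $3k-3d$ and the $b_i$ have degree $d$ and prescribed leading coefficients. Therefore
\[
\Pi_k(c)=\sum_{d=0}^k\frac{c^{3k-3d}}{(3k-3d)!\,(d!)^3}.
\]
In this case Theorem~\ref{thm:period} is a specialisation of the mirror theorem for local $\PP^2$, with $c^Y=Q(1-2Q^{-3}+5Q^{-6}-\cdots)$.
\end{Remark}

\section{Virtual multiplicities of clean curves}\label{sec:mult}

Let $\Mb(W_X)$ and $\Mb(W_Y)$ be the spaces of stable maps without markings. Let $\Mb(W_\cX)$ be the space of twisted stable maps \cite{AGV} with any number of markings, all in junior sectors. Composition and stabilisation define
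\[
p\colon\Mb(W_\cY)\to\Mb(W_X),
\]
which is proper once the discrete data are fixed. By crepancy, and because junior markings do not change it, the virtual dimension depends only on the degree over $\mathbf P$. It equals the dimension of the components of $\cN$ of that degree.

\begin{Definition}
A clean curve $f$ is \emph{good} if composition with $\pi$ maps a neighbourhood of $f$ in $\cN$ homeomorphically onto an open subset of $\Mb(W_X)$, in the analytic topology.
\end{Definition}

Let $f$ be good, let $U$ be a small ball around it, and regard $U$ as an open subset of $\Mb(W_X)$. Let $\zeta_1,\dots,\zeta_m$ be the points where $f$ meets $\cE$, with $f(\zeta_i)\in\cE_{j_i}$. A point of $p^{-1}(f)$ consists of the unique lift of $\pi\circ f$ to $W_\cY$, together with possibly empty trees which are attached at the $\zeta_i$ and contracted in $W_X$.

We record a \emph{decoration} $\delta_i$ at each $\zeta_i$. For $\cY=Y$ it is the numerical class $\beta$ of the tree. For $\cY=\cX$ it is the vector $\nu\in\mathbb N^r$ which counts the markings of each type lying over $\zeta_i$. There is at least one such marking. If there is exactly one, then there is no tree and the marking has type $j_i$. The decoration with no tree is called \emph{trivial} and is denoted by $\circ$.

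Decorations are locally constant on $p^{-1}(U)$. Let $M(\delta)$ be the open and closed part with decorations $\delta=(\delta_1,\dots,\delta_m)$ and, for $\cX$, with a fixed distribution of the labels of the markings. It is proper over $U$, and its virtual dimension is $\dim U$. So in Borel--Moore homology
\[
p_*[M(\delta)]^\vir=\mu(f;\delta)\,[U]
\]
for a number $\mu(f;\delta)\in\Q$. This number is locally constant on the space of good curves with ordered intersection points. The main result of this section is the following.

\begin{Proposition}\label{prop:product}
There are numbers $\mu_j(\delta)$ with $\mu_j(\circ)=1$ such that, for every $k\ge1$ and every good section $f$ of the bundle $W_Y$ associated with $\cO_{\PP^1}(k)$,
\[
\mu(f;\delta)=\mu_{j_1}(\delta_1)\cdots\mu_{j_m}(\delta_m).
\]
\end{Proposition}

Given this, we define series of the form \eqref{eq:mirror} by
\begin{equation}\label{eq:defc}
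c_j^Y:=Q_j\sum_\beta\mu_j(\beta)Q^\beta,\qquad c_j^\cX:=\sum_\nu\mu_j(\nu)\frac{t^\nu}{\nu!}.
\end{equation}
The idea of the proof is to glue a second curve to $f$ and to move one intersection point across the node. We first show that there are enough good curves.

\begin{Lemma}\label{lem:lift}
Let $\Phi\colon A\to W_X$ be a morphism from a smooth variety, and let $A_0\subset A$ be a smooth locally closed subvariety. Suppose that $\Phi|_{A_0}$ lifts to $\varphi\colon A_0\to W_Y$ and that $\varphi$ is a submersion at $a\in A_0$. Then $\varphi$ extends to a holomorphic lift of $\Phi$ near $a$.
\end{Lemma}

\begin{proof}
Put $d=\dim W_Y$. The form $\eta=\Phi^*\Omega$ is defined on a dense open set near $a$. It is regular on a resolution of the indeterminacy of $A\dashrightarrow W_Y$, and hence on $A$. It is a closed, decomposable $d$-form. Its restriction to $A_0$ is $\varphi^*\Omega$, which does not vanish at $a$. So the kernel of $\eta$ is a regular foliation of codimension $d$ near $a$.

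Choose a $d$-dimensional submanifold $A_1\subset A_0$ through $a$ on which $\varphi$ is \'etale. It is transverse to the foliation, so there is a local retraction $\varrho$ onto $A_1$ along the leaves. On a dense open set $\ker\eta=\ker d\Phi$. By continuity $\Phi$ is constant on the leaves, and $\varphi\circ\varrho$ is a lift of $\Phi$. On $A_0$ it agrees with $\varphi$, since the two agree over $W_X^\reg$.
\end{proof}

\begin{Lemma}\label{lem:good}
Let $D$ be a component of $\cN$, or a component of the divisor of nodal curves in $\cN$. Then the good curves contain a dense Zariski open subset of $D$.
\end{Lemma}

\begin{proof}
Let $M^\circ\subset\Mb(W_X)$ be the open set of curves having no component and no node in the singular locus. Each point of $M^\circ$ has a unique lift to $W_Y$ without trees. We must show that this lift varies continuously near $\pi\circ f$, for general $f\in D$.

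Let $\kappa\colon B\to M^\circ_{\mathrm{red}}$ be a resolution of singularities. After shrinking $D$, we may assume that $D$ maps isomorphically onto its image in $M^\circ$, and that its preimage in $B$ is a finite union of smooth strata, each submersive over $D$. Let $b\in\kappa^{-1}(\pi\circ f)$ lie in the stratum $B_0$. Since $f^*TW_Y$ is globally generated, the evaluation map from the universal curve over $D$ is a submersion at each $\zeta_i$. The same is then true over $B_0$. Apply Lemma~\ref{lem:lift} to the universal curves over $B$ and $B_0$ at the points $\zeta_i$. Elsewhere along $f$ the map $\pi$ is an isomorphism. So the family over $B$ lifts to $W_Y$ near $b$.

The lift is thus continuous on a neighbourhood of $\kappa^{-1}(\pi\circ f)$. As $\kappa$ is proper and surjective, it is continuous on a neighbourhood of $\pi\circ f$.
\end{proof}

\begin{Lemma}\label{lem:trivial}
For every good curve, $\mu(f;\circ,\dots,\circ)=1$.
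\end{Lemma}

\begin{proof}
For $\cY=Y$ the space $M(\circ,\dots,\circ)$ is $U$, which is unobstructed. Let $\cY=\cX$. Near a smooth point of $\cE$, the $G$-cover is a union of cyclic covers branched along $\cE$, and the map from this cover to $V$ extends holomorphically over the branch locus. Taking roots at the $\zeta_i$ therefore gives a holomorphic family of twisted stable maps $\tilde f$ over $U$. This family is a bijection from $U$ to $M(\circ,\dots,\circ)$.

Let $\varpi$ be the map from the twisted curve to $C$. Logarithmic vector fields lift to the cyclic covers, so differentiation gives a map of vector bundles on $C$,
\[
f^*TW_Y(-\log\cE)\to\varpi_*\tilde f^*TW_\cX,
\]
which is an isomorphism away from the $\zeta_i$. On a local frame of the source, $\Omega$ vanishes to order one at $\zeta_i$. On a local frame of the target it vanishes to order equal to the age of $C_{j_i}$, which is also one. So the map is an isomorphism.

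Thus $\tilde f$ has the same tangent and obstruction spaces as the map of pairs $(C,\sum\zeta_i)\to(W_Y,\cE)$. By transversality these are the tangent and obstruction spaces of $f$. Hence $M(\circ,\dots,\circ)$ is smooth and unobstructed. Its points have no automorphisms, and it has degree one over $U$.
\end{proof}

\begin{Lemma}\label{lem:split}
Let $F=f\cup h$ be a nodal clean curve such that $F$, $f$ and $h$ are good. For decorations $\delta$ on $f$ and $\delta'$ on $h$,
\[
\mu(F;\delta,\delta')=\mu(f;\delta)\,\mu(h;\delta').
\]
\end{Lemma}

\begin{proof}
The node maps to $W_X^\reg$. Near it, every curve in $M(\delta,\delta')$ maps isomorphically onto its image in $\mathbf P$. So the smoothing parameter $\varepsilon$ of this node is pulled back from $\Mb(W_X)$. By the splitting axiom, the Gysin restriction of $[M(\delta,\delta')]^\vir$ to $\varepsilon=0$ is the restriction to the diagonal of $W_X^\reg\times W_X^\reg$ of the product of the virtual classes for $f$ and $h$, each with one extra marking. This marking varies in a smooth open part of the universal curve. Gysin maps commute with $p_*$. On $\cN$ the function $\varepsilon$ and the two evaluation maps are submersions. Hence the two sides push forward to $\mu(F;\delta,\delta')$ and $\mu(f;\delta)\mu(h;\delta')$ times the fundamental class of $U\cap\{\varepsilon=0\}$.
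\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:product}]
By a \emph{family} we mean an irreducible component of the space of clean sections, for some $k$, with ordered intersection points. By Lemma~\ref{lem:good} the good curves in a family form a connected dense set, on which $\mu$ is constant. For each $j$ choose a family of sections $h$, for some $k'\ge1$, whose first intersection point lies on $\cE_j$. Put
\[
\mu_j(\delta):=\mu(h;\delta,\circ,\dots,\circ).
\]
If there is no such family, put $\mu_j(\circ)=1$ and $\mu_j(\delta)=0$ otherwise.

Consider any family of sections $f$ for $\cO(k)$, and put $j=j_1$. We work over $\mathbf P=\PP^1\times\PP^1$ with $L=\cO(k,k')$. Regard the $f$ as curves over the horizontal lines, and the $h$ as curves over the vertical lines. This multiplies the moduli spaces locally by a smooth factor and does not change $\mu$. For both families, evaluation at the first intersection point is a submersion to the irreducible divisor $\cE_j$. We can therefore choose general $f$ and $h$ whose first intersection points have the same image. Glue them there to get a stable map $F_0$. It is not clean, but $F_0^*TW_Y$ is globally generated. Let $B$ be a small ball around $F_0$ in $\Mb(W_Y)$, which is smooth at $F_0$.

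Near the node, the universal curve over $B$ has coordinates $(x,y,b')$, and its projection to $B$ is $(x,y,b')\mapsto(xy,b')$. Let $e$ be the pull-back of a local equation of $\cE_j$. The derivatives $\del_xe$ and $\del_ye$ are non-zero at the origin, because $f$ and $h$ are transverse to $\cE_j$. Also $\del_{b'}e\ne0$, because global sections of $F_0^*TW_Y$ move the node off $\cE_j$. Hence $\Sigma:=\{e=0\}$ is a connected manifold and a branched double cover of $B$.

Let $F=f'\cup h'$ be a general nodal curve in $B$. By Lemma~\ref{lem:good}, the curves $F$, $f'$ and $h'$ are good. The two points of $\Sigma$ over $F$ are the first intersection points of $f'$ and of $h'$. The curves in $B$ which are not good lie in a proper analytic subset, and being good is an open condition. So these two points can be joined by a path in $\Sigma$ lying over good curves. Its image is a loop in $B$ which exchanges the two points and fixes all other intersection points. Since $\mu$ is constant along this loop, Lemma~\ref{lem:split} gives
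\[
\mu(f;\delta_1,\delta_2,\dots,\delta_m)\,\mu(h;\circ,\circ,\dots,\circ)=\mu(f;\circ,\delta_2,\dots,\delta_m)\,\mu(h;\delta_1,\circ,\dots,\circ).
\]
By Lemma~\ref{lem:trivial} this says that $\mu(f;\delta)=\mu_{j_1}(\delta_1)\,\mu(f;\circ,\delta_2,\dots,\delta_m)$. Repeat the argument at $\zeta_2,\dots,\zeta_m$ and apply Lemma~\ref{lem:trivial} once more.
\end{proof}

\section{The proof of Theorem~\ref{thm:period}}\label{sec:period}

Take $\mathbf P=\PP^1$ and $L=\cO(k)$. Choose $x_0$ very general, so that for all $k$ the general point of every component of $Z_k$ is good. This is possible by Proposition~\ref{prop:dim} and Lemma~\ref{lem:good}. Let $M_k:=p^{-1}(Z_k)$. We give it the Gysin restriction of $[\Mb(W_\cY)]^\vir$ under evaluation at $\infty$, a class of dimension $nk$.

The torus $S$ acts on $W_\cY$. It acts trivially on the fibre over $\infty$, and through $\lambda=kz$ on the fibre over $0$. Consider the generating series
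\[
I_k:=\sum(\text{weight})\int_{[M_k]^\vir}1
\]
of $S$-equivariant integrals. The sum is over the discrete data. The weight is $\prod Q_j^{\deg\cE_j}$ for $Y$, and $t^\nu/\nu!$ for $\cX$, where $\nu$ counts all the markings. We compute $I_k$ in two ways.

First push forward to $Z_k$. Since $\dim Z_k=nk$, the push-forward is a combination of the fundamental classes of the components. Its coefficients can be computed non-equivariantly at a general point $f$. There evaluation at $\infty$ is a submersion on $\cN$, so they are sums of the numbers $\mu(f;\delta)$. By Proposition~\ref{prop:product} and \eqref{eq:defc}, the weighted coefficient of $[Z]$ is $\prod_j(c_j^\cY)^{m_j(Z)}$. For $\cX$ we use here that distributing labelled markings among the $\zeta_i$ multiplies exponential generating series. Therefore
\[
I_k=z^{-nk}\,\Pi_k(c^\cY).
\]

Now apply virtual localisation \cite{GP} on $M_k$. All fixed points lie over $f_0$. The lift of $f_0$ to $W_\cY$ passes through $y_0$ at $\zeta=0$, is untwisted there, and lies over $X^\reg$ elsewhere. For $Y$ it has degree $ke_j$ on $\cE_j$. The vertical tangent bundle along it is $\bigoplus\cO(kw_i)$. The sections of $\cO(kw_i)$ vanishing at $\infty$ have weights $z,2z,\dots,kw_iz$, and there are no obstructions. As $\sum w_i=n$, this section contributes $z^{-nk}/\prod(kw_i)!$ times its weight.

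Every other point over $f_0$ is obtained by attaching a stable map to the fibre $\cY$ over $0$, with an untwisted node at $y_0$. The gluing condition contributes $[y_0]$. Moving the node along the section contributes $1/z$, and smoothing it contributes $1/(z-\psi)$. These are exactly the terms of the localisation formulas for \eqref{eq:PY} and \eqref{eq:PX} at $\lambda=kz$, a substitution which is allowed by Lemma~\ref{lem:P}. Hence
\[
I_k=\frac{z^{-nk}}{\prod(kw_i)!}\,P_\cY(k,t).
\]
Comparing the two expressions proves the theorem. \qed

\medskip
The series $c^\cX$ and $P_\cX$ do not involve $x_0$. So $\Pi_k$ is independent of the very general point $x_0$, and depends only on $G\subset\SL(n,\C)$.

\section{The Picard--Fuchs module}\label{sec:PF}

From now on $n=3$. Let $F\supset\C(c)$ be a field to which the derivations $\del_{c_j}$ extend as commuting derivations. Let
\[
\cD_F:=F[\lambda,z]\langle z\del_{c_1},\dots,z\del_{c_r}\rangle,
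\]
graded so that $\lambda$, $z$ and $z\del_{c_j}$ have degree one. Let $\cI_F$ be the left ideal spanned by the homogeneous operators $D$ such that $D|_{\lambda=k,\,z=1}\Pi_k=0$ for all $k\ge1$.

\begin{Definition}
The \emph{Picard--Fuchs module} of $G$ is $\cM:=\cD_{\C(c)}/\cI_{\C(c)}$. We denote the class of the identity operator by $\one$.
\end{Definition}

Expanding the coefficients of an operator in a basis of $F$ over $\C(c)$ shows that $\cD_F/\cI_F=F\otimes\cM$. The substitution \eqref{eq:mirror} is invertible. It embeds $\C(c)$ in $K_\cY$, and $\cD_{K_\cY}$ acts on $H_\cY$ through the quantum connection.

\begin{Proposition}\label{prop:iso}
For $\cY=\cX$ and $\cY=Y$, the map $D\one\mapsto D1$ is a well-defined isomorphism of graded $\cD_{K_\cY}$-modules $K_\cY\otimes\cM\to H_\cY$. In particular, $\cM$ is free of rank $N$ over $\C(c)[\lambda,z]$.
\end{Proposition}

By Lemma~\ref{lem:three} we can fix multi-indices $\alpha_1=0,\alpha_2,\dots,\alpha_N$ such that the matrix $(\omega_\rho^{\alpha_i})$ is invertible. The key point is a lower bound for the rank, which we obtain from the orbifold.

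\begin{Lemma}\label{lem:rank}
The module $\cM$ has rank at least $N$ over $\C(c)[\lambda,z]$.
\end{Lemma}

\begin{proof}
We show that the elements $(z\del_t)^{\alpha_i}\one$ of $K_\cX\otimes\cM$ are linearly independent over $K_\cX[\lambda,z]$. Given a non-trivial homogeneous relation, set $z=1$ and clear denominators. By Theorem~\ref{thm:period} we obtain $a_i\in\C[[t]][s]$, not all zero, such that
\[
\sum_ia_i(s,t)\,\del_t^{\alpha_i}P_\cX(s,t)=0
\]
for $s=1,2,\dots$. The Taylor coefficients in $t$ of the left-hand side are polynomials in $s$, so it vanishes identically.

Substitute $t=x/s$. Each $s^{|\alpha_i|}a_i(s,x/s)$ is a Laurent series in $s^{-1}$ whose coefficients are \emph{polynomials} in $x$. Consider the highest power of $s$ which occurs in any of them, and let $b_i(x)$ be its coefficients. By Lemma~\ref{lem:P}(2),
\[
\sum_\rho(\dim\rho)^2\Big(\sum_ib_i(x)\,\omega_\rho^{\alpha_i}\Big)e^{\omega_\rho\cdot x}=0.
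\]
Distinct exponentials are linearly independent over $\C[x]$. So every bracket vanishes, and then every $b_i$ does. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:iso}]
Write $K=K_\cY$. Suppose that $D\in\cD_K$ is homogeneous and $D1=0$ in $H_\cY$. Then $DJ_\cY=0$, and hence $DP_\cY=0$. By Lemma~\ref{lem:P} we may set $s=k$, and Theorem~\ref{thm:period} gives $D\in\cI_K$. We obtain a surjection
\[
H_\cY\supset\cD_K1\longrightarrow K\otimes\cM.
\]
The source is torsion-free of rank at most $N$ over $K[\lambda,z]$, and the target has rank at least $N$. So this map is an isomorphism.

For $\cY=Y$ we have $\cD_K1=H_Y$. Indeed, modulo $q$, $\lambda$ and $z$ the operators $\nabla_j$ are cup products with divisors, and these generate $H^*(Y)$ by Lemma~\ref{lem:three}. Hence $\cM$ has the Hilbert series of $H_Y$, which is also that of $H_\cX$. The inclusion $\cD_K1\subset H_\cX$ is therefore an equality too.
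\end{proof}

So far everything is formal. Fix $Y$, and let $y_a$ be the same Laurent monomial in $c$ as $q_a$ is in $Q$. Then $y_a=q_a(1+O(q))$, so $\C[[q]]=\C[[y]]$. Choose monomials $D_1=1,D_2,\dots,D_N$ in the operators $zy_a\del_{y_a}$ such that the corresponding monomials in the $p_a$ form a basis of $H^*(Y)$. The $D_b1$ are a basis of $H^*_T(Y)\otimes\C[[y]][z]$, and so the $D_b\one$ are a basis of $\cM$. Consider the matrices
\[
\cG_\cY:=(D_b1)_b,\qquad\Phi_\cY:=(D_bJ_\cY)_b=\mathsf S\,\cG_\cY.
\]
The first represents the isomorphism of Proposition~\ref{prop:iso}. The second is a fundamental solution of $\cM$. A series in $\lambda$ and $z^{\pm1}$ will be called convergent if the coefficient of each monomial in these variables converges. For $\Phi_Y$ this refers to $\Psi_Y:=e^{-\sum p_a\log y_a/z}\,\Phi_Y$. We put $\Psi_\cX:=\Phi_\cX$.

\begin{Proposition}\label{prop:conv}
The series $\Phi_\cY$, $c^\cY$ and $\cG_\cY$, and the quantum product of $\cY$, converge near $y=0$ if $\cY=Y$, and near $c=0$ if $\cY=\cX$.
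\end{Proposition}

\begin{proof}
We begin with $\Phi_\cY$. By homogeneity we may set $z=1$.

Let $\cY=Y$. The matrices of the operators $y_a\del_{y_a}$ in the basis $D_b\one$ are polynomials in $\lambda$ whose coefficients lie both in $\C(y)$ and in $\C[[y]]$. These coefficients are thus holomorphic at $y=0$. Modulo any power of $\lambda$, the entries of $\Psi_Y$ are therefore a formal power series solution of a finite system $\sum_ay_a\del_{y_a}\Psi=A(y)\Psi$ with $A$ holomorphic. Such a solution converges, by the usual majorant estimate: the inverse of $d-A(0)$ is $O(1/d)$ for large $d$.

Let $\cY=\cX$. The equivariant Chen--Ruan ring with $\lambda$ inverted is $Z(\C G)[\lambda^{\pm1}]$, and $\phi_j$ corresponds to $\lambda C_j$. So at $c=z=0$ the elements $(z\del_c)^{\alpha_i}1$ form a basis for $\lambda\ne0$. Consequently, for $z=1$, the $\del_c^{\alpha_i}1$ are a basis of $H_T^*(\cX)$ over $\C(s)[[c]]$. In this basis the connection matrices have entries in $\C(c,s)\cap\C(s)[[c]]$. They thus have a common denominator $v(c,s)$ with $v(0,s)\not\equiv0$. Choose a circle $|s|=R$ on which $v(0,s)$ has no zero. The matrices are holomorphic for $|c|<\epsilon$ and $s$ near this circle, and hence so is the solution $(\del_c^{\alpha_i}J_\cX)_i$. The Taylor coefficients of $J_\cX$ in $c$ are polynomials in $s$. By Cauchy's estimates and the maximum principle, $J_\cX$ converges for $|c|<\epsilon$ and $|s|\le R$. So $\Phi_\cX$ converges.

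In both cases the coefficient of $z^{-1}$ in $J_\cY$ is $\tau$, as a function of $c$. So the inverse of $c^\cY$ converges, and hence $c^\cY$ does.

Next, $\cG_\cY^{-1}$ is the unique matrix $\Gamma$ with entries in $K_\cY[\lambda,z]$ such that
\begin{equation}\label{eq:birkhoff}
\Psi_\cY\,\Gamma=1+O(z^{-1}).
\end{equation}
Indeed, if $\Psi_\cY\Gamma=O(z^{-1})$, then $\cG_\cY\Gamma$ is both polynomial in $z$ and $O(z^{-1})$, so $\Gamma=0$. By homogeneity, \eqref{eq:birkhoff} is a finite system of linear equations with convergent coefficients, for finitely many unknown functions. So $\cG_\cY$ is meromorphic. The same follows for quantum multiplication by the $\phi_j$, and then for the whole quantum product, because the $\phi_j$ generate it over $K_\cY[\lambda]$. Finally, a meromorphic germ which is also a formal power series is holomorphic.
\end{proof}

Let $M\subset(\C^*)^r$ be a dense Zariski open set on which the connection matrices in the basis $D_b\one$ are regular. Modulo each power of $\lambda$, the matrix $\Phi_\cY$ solves a linear system which is regular on $M$. So $\Phi_\cY$ and $\tau$ continue holomorphically along every path in $M$. By \eqref{eq:birkhoff} and Cramer's rule, $\cG_\cY$ and the quantum product continue meromorphically.

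\section{Comparison of the pairings}\label{sec:pairing}

By Propositions~\ref{prop:iso} and~\ref{prop:conv}, the pairings of $\cX$ and $Y$ give germs of flat pairings $B_\cX$ and $B_Y$ on $\cM$. Their entries are polynomials in $\lambda^{\pm1}$ and $z$ with holomorphic coefficients. Any such germ continues along paths in $M$. Indeed, for each fixed $\lambda,z\ne0$ it solves a linear differential system, and its finitely many coefficients are recovered by interpolation.

\begin{Proposition}\label{prop:pair}
The germs $B_\cX$ and $B_Y$ are restrictions of the same flat pairing on $\cM$ with values in $\C(c)[\lambda^{\pm1},z]$.
\end{Proposition}

This rests on a version of Schur's lemma for the quantum connection of $\cX$.

\begin{Lemma}\label{lem:schur}
Let $\Xi$ be a homogeneous endomorphism of $H_T^*(\cX)\otimes\C[[t]][\lambda^{\pm1},z]$, linear over $\C[[t]][\lambda^{\pm1},z]$, which commutes with all $\nabla_j$. Then $\Xi$ is a scalar, independent of $t$.
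\end{Lemma}

\begin{proof}
Set $\lambda=1$ and identify the Chen--Ruan ring with $Z(\C G)$. Tseng's quantum Riemann--Roch theorem \cite[Corollary~1]{Tse} says that Givental's Lagrangian cone of $\cX$ is the image of the cone of $BG$ under an operator $\Delta$ which is diagonal in the basis of conjugacy classes. The cone of $BG$ is a product of cones of a point, one for each central idempotent \cite{JK}. Comparing tangent spaces gives
\[
\mathsf S(t,z)=\Delta(z)\,e^{u(t)/z}\,R(t,z).
\]
Here $R$ is an invertible matrix of power series in $t$ and $z$, and $u=\sum t_jC_j+O(t^2)$ is a series in $Z(\C G)$. On the class of an element $g$ with eigenvalues $e^{2\pi ia_i}$, the operator $\Delta$ is multiplication by
\[
\Delta_g=\exp\Big(\sum_i\sum_{m\ge2}\frac{B_m(a_i)}{m(m-1)}z^{m-1}\Big),
\]
where the $B_m$ are the Bernoulli polynomials. This is the power series factor in Stirling's expansion of $\prod_i\Gamma(s+1-a_i)$, with $s=1/z$.

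Flatness means that $\Xi(t)=\mathsf S^{-1}\,\Xi(0)\,\mathsf S$. Put $\Theta:=\Delta^{-1}\Xi(0)\Delta$. Since $\Xi(t)$ contains no negative powers of $z$, neither does $e^{-u/z}\Theta e^{u/z}$. In the basis of idempotents its entries are $\Theta_{\rho\sigma}(z)e^{(u_\sigma-u_\rho)/z}$. For $\rho\ne\sigma$ we have $u_\rho\ne u_\sigma$ by Lemma~\ref{lem:three}, so the exponential has poles of unbounded order and $\Theta_{\rho\sigma}=0$. Thus $\Theta$ is multiplication by a central element $\sum_g\vartheta_g(z)\,g$.

Suppose that $\vartheta_g\ne0$ for some $g\ne1$. Two of the entries of $\Xi(0)$ are non-zero constant multiples of $\vartheta_g\Delta_g/\Delta_1$ and $\vartheta_g\Delta_1/\Delta_{g^{-1}}$. Both are polynomials in $z$. Hence $F:=\Delta_g\Delta_{g^{-1}}/\Delta_1^2$ is a rational function of $s$. By the functional equation of $\Gamma$,
\[
\frac{F(s+1)}{F(s)}=\prod_{a_i\ne0}\frac{(s+a_i)(s+1-a_i)}{s(s+1)}.
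\]
For a rational function $F$, the orders of the left-hand side at the integers add up to zero. On the right-hand side they add up to a negative number. This contradiction shows that $\Theta$ is a scalar, and so is $\Xi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pair}]
Let $B$ be a germ of a homogeneous flat pairing of degree $-3$, of the kind described above. Continue it to a general point close to $c=0$, and write $B=B_\cX(\cdot,\Xi\,\cdot)$. Then $\Xi$ is a flat endomorphism of the quantum connection of $\cX$, with entries polynomial in $\lambda^{\pm1}$ and $z$. This connection is holomorphic on a ball around $t=0$, so $\Xi$ extends to that ball. By Lemma~\ref{lem:schur}, $B$ is $B_\cX$ times a function of $\lambda$ and $z$ alone. If $B(\one,\one)$ involves only the monomial $\lambda^{-3}$, this function is a constant, by \eqref{eq:pairing}. For $B=B_Y$ the constant is one, again by \eqref{eq:pairing}.

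It remains to prove rationality. Consider pairings of degree $-3$ whose entries involve only the monomials occurring in $B_\cX$. For the vector $b$ of their coefficients, flatness is a system of the form
\[
\del_{c_j}b=A_jb,\qquad A'b=0,
\]
with matrices $A_j$ and $A'$ over $\C(c)$. Add the integrability conditions, and differentiate the algebraic equations until their rank stabilises. This produces a subspace defined over $\C(c)$ which, at a general point, is spanned by the local solutions. By the first paragraph it is a line. The element of this line with $B(\one,\one)=1/(|G|\lambda^3)$ is rational, and it equals $B_\cX$.
\end{proof}

\section{The proofs of Theorems~\ref{thm:main} and~\ref{thm:triple}}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The module $\cM$ is defined by the polynomials $\Pi_k$, which depend only on $G$. Its pairing is the unique one which is flat, homogeneous and normalised as in \eqref{eq:pairing}, so it too depends only on $G$. Parts (1) and (2) are Proposition~\ref{prop:conv}. Part (3) follows from Propositions~\ref{prop:iso}, \ref{prop:conv} and~\ref{prop:pair}.
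\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:triple}]
Put $\theta_j:=zc_j\del_{c_j}$ and define
\[
\Yuk_{ijl}:=(\one,\theta_i\theta_j\theta_l\one)\big|_{z=0}.
\]
This has degree zero, so it lies in $\C(c)$. Modulo $z$, the operator $\theta_j$ acts on $H_\cY$ as quantum multiplication by $\sum_a(\del t_a/\del\log c_j)\,\phi_a$. This gives (1). Part (3) follows by setting $t=0$ for $\cX$, where the quantum product is that of $Z(\C G)$.

For $Y$, part (1) and \eqref{eq:mirror} show that $\Yuk_{ijl}$ is a series in the monomials $c^\beta=\prod c_j^{\beta\cdot E_j}$, with $\beta$ effective and with constant term $\int_YE_iE_jE_l$. It converges near $y=0$, so its coefficients grow at most exponentially in $|\beta|:=\sum_a\beta\cdot p_a$. If $A=-\sum a_jE_j$ is ample, then $A\cdot\beta\ge\epsilon|\beta|$ for some $\epsilon>0$ and all effective $\beta$. At $c_j=e^{Ra_j}$ we therefore have $c^\beta\le e^{-R\epsilon|\beta|}$. For large $R$ the series converges absolutely near this point, and it tends to its constant term as $R\to\infty$. This proves (2).
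\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:crc}]
The continuation was constructed at the end of Section~\ref{sec:PF}. At a general end point, $\cG_Y\cG_\cX^{-1}$ intertwines the quantum connections and preserves units, degrees and, by Proposition~\ref{prop:pair}, pairings. At $z=0$ it intertwines quantum multiplication by the tangent vectors $\del_{c_j}$. These generate both algebras, so it is an isomorphism of Frobenius algebras. Finally, $\Phi_Y$ and $\Phi_\cX$ are fundamental solutions of the same system. Hence $\mathbb U:=\Phi_Y\Phi_\cX^{-1}$, a matrix over $\C[z^{\pm1}][[\lambda]]$, is independent of $c$. It preserves degrees and pairings because $\mathsf S$ and $\cG_Y\cG_\cX^{-1}$ do, and the first columns give $J_Y=\mathbb UJ_\cX$.
\end{proof}

\begin{thebibliography}{99}\small\itemsep=0pt
\bibitem{AGV} Abramovich D., Graber T., Vistoli A., Gromov--Witten theory of Deligne--Mumford stacks, \emph{Amer. J. Math.} \textbf{130} (2008).
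\bibitem{Bat} Batyrev V., Non-Archimedean integrals and stringy Euler numbers of log-terminal pairs, \emph{J. Eur. Math. Soc.} \textbf{1} (1999).
\bibitem{Bra} Braverman A., Instanton counting via affine Lie algebras I, \emph{CRM Proc. Lecture Notes} \textbf{38} (2004).
\bibitem{BKR} Bridgeland T., King A., Reid M., The McKay correspondence as an equivalence of derived categories, \emph{J. Amer. Math. Soc.} \textbf{14} (2001).
\bibitem{BM} Brini A., Ma J., Integral and higher-genus quantum McKay correspondence in type D, arXiv:2610.22359.
\bibitem{BMS} Brini A., Ma J., Strachan I., Dubrovin duality and mirror symmetry for ADE resolutions, 2025.
\bibitem{BG1} Bryan J., Gholampour A., Root systems and the quantum cohomology of ADE resolutions, \emph{Algebra Number Theory} \textbf{2} (2008).
\bibitem{BG2} Bryan J., Gholampour A., The quantum McKay correspondence for polyhedral singularities, \emph{Invent. Math.} \textbf{178} (2009).
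\bibitem{BG3} Bryan J., Gholampour A., Hurwitz--Hodge integrals, the $E_6$ and $D_4$ root systems, and the crepant resolution conjecture, arXiv:0708.4244.
\bibitem{CCLT} Chan K., Cho C.-H., Lau S.-C., Tseng H.-H., Gross fibrations, SYZ mirror symmetry, and open Gromov--Witten invariants for toric Calabi--Yau orbifolds, \emph{J. Differential Geom.} \textbf{103} (2016).
\bibitem{CCIT} Coates T., Corti A., Iritani H., Tseng H.-H., A mirror theorem for toric stacks, \emph{Compos. Math.} \textbf{151} (2015).
\bibitem{CIJ} Coates T., Iritani H., Jiang Y., The crepant transformation conjecture for toric complete intersections, \emph{Adv. Math.} \textbf{329} (2018).
\bibitem{CIT} Coates T., Iritani H., Tseng H.-H., Wall-crossings in toric Gromov--Witten theory I: crepant examples, \emph{Geom. Topol.} \textbf{13} (2009).
\bibitem{CI} Craw A., Ishii A., Flops of $G$-Hilb and equivalences of derived categories by variation of GIT quotient, \emph{Duke Math. J.} \textbf{124} (2004).
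\bibitem{dFD} de Fernex T., Docampo R., Terminal valuations and the Nash problem, \emph{Invent. Math.} \textbf{203} (2016).
\bibitem{DW} Degeratu A., Walpuski T., Rigid HYM connections on tautological bundles over ALE crepant resolutions in dimension three, \emph{SIGMA} \textbf{12} (2016), 017, arXiv:1207.6938.
\bibitem{Giv96} Givental A., Equivariant Gromov--Witten invariants, \emph{Int. Math. Res. Not.} (1996).
\bibitem{Giv98} Givental A., A mirror theorem for toric complete intersections, \emph{Progr. Math.} \textbf{160} (1998).
\bibitem{GP} Graber T., Pandharipande R., Localization of virtual classes, \emph{Invent. Math.} \textbf{135} (1999).
\bibitem{Hu} Hu X., The quantum McKay correspondence for singularities of type D, 2013.
\bibitem{Iri09} Iritani H., An integral structure in quantum cohomology and mirror symmetry for toric orbifolds, \emph{Adv. Math.} \textbf{222} (2009).
\bibitem{Iri17} Iritani H., Shift operators and toric mirror theorem, \emph{Geom. Topol.} \textbf{21} (2017).
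\bibitem{IR} Ito Y., Reid M., The McKay correspondence for finite subgroups of $\SL(3,\C)$, in \emph{Higher-Dimensional Complex Varieties}, de Gruyter, 1996.
\bibitem{JK} Jarvis T., Kimura T., Orbifold quantum cohomology of the classifying space of a finite group, \emph{Contemp. Math.} \textbf{310} (2002).
\bibitem{KY} Keel S., Yu T.Y., The Frobenius structure theorem for affine log Calabi--Yau varieties containing a torus, \emph{Ann. of Math.} \textbf{198} (2023).
\bibitem{Kol} Koll\'ar J., \emph{Rational Curves on Algebraic Varieties}, Springer, 1996.
\bibitem{McL} McLean M., Birational Calabi--Yau manifolds have the same small quantum products, \emph{Ann. of Math.} \textbf{191} (2020).
\bibitem{Ruan} Ruan Y., The cohomology ring of crepant resolutions of orbifolds, \emph{Contemp. Math.} \textbf{403} (2006).
\bibitem{Tse} Tseng H.-H., Orbifold quantum Riemann--Roch, Lefschetz and Serre, \emph{Geom. Topol.} \textbf{14} (2010), arXiv:math/0506111.
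\end{thebibliography}

\end{document}
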